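\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,geometry}

\newcommand{\B}{\mathbb{B}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\J}{\mathbb{J}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\dia}{\diamondsuit}
\newcommand{\rs}{{\upharpoonright}}
\DeclareMathOperator{\RO}{RO}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\dom}{dom}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{question}[thm]{Question}

\begin{document}

\title{A model with exactly one Souslin line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
It is consistent relative to {\sf ZFC} that there is exactly one Souslin line up to isomorphism. In our model there are small and big Souslin algebras, all of them are chain homogeneous, and no Souslin tree is free. We also show that $\dia$ does not imply the existence of a chain homogeneous Souslin algebra. This answers two questions of Scharfenberger-Fabian and one of Shelah and Zapletal.
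\end{abstract}
\maketitle

\section*{Introduction}

In 1920 Souslin asked whether the countable chain condition can replace separability in Cantor's characterisation of the real line. The question is independent of {\sf ZFC} (see \cite{DJ}), and one may go on to ask how few counterexamples there can be if there are any. New order types are trivially obtained by removing endpoints or inserting real intervals. So by a \emph{Souslin line} we shall mean a non-trivial, complete, dense, c.c.c.\ linear order with two endpoints and without non-trivial separable intervals.

The maximal chains of a Souslin algebra are Souslin lines, and the algebra is called \emph{chain homogeneous} if they are pairwise isomorphic. Scharfenberger-Fabian \cite{SF} proved that $\dia^+$ yields chain homogeneous Souslin algebras, both \emph{small} ones, which have $\aleph_1$ complete generators, and \emph{big} ones, which do not. He asked whether $\dia$ suffices, and whether there is a model with exactly one Souslin line.

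We construct such a model, without large cardinals. It contains small and big Souslin algebras, and all maximal chains of all its Souslin algebras have the same order type. Any two of its normal Souslin trees are isomorphic on a club of levels, so none of them is free. This settles the problem of Shelah and Zapletal \cite{SZ}, recorded as open in \cite{KS}, whether the existence of a Souslin tree implies that of a free one. We also give a negative answer to the question about $\dia$.

Models with few Souslin trees go back to Abraham and Shelah \cite[\S4]{AS85}, who keep a free tree Souslin while specialising all Aronszajn trees without Souslin subtrees; see also Larson \cite{La}. Krueger \cite{Kr} makes the normal Aronszajn trees without Souslin subtrees club isomorphic while preserving a Souslin tree. Our task is to add isomorphisms between the preserved trees themselves. The closest earlier work is that of Krueger and Stejskalov\'a \cite{KS}, who add automorphisms to a free Souslin tree by countable approximations. They add them all at once, and point out the obstacle to an iteration: their arguments need freeness, which the first automorphism destroys.

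We replace freeness by a property that survives iteration. Over a suitable countable elementary submodel $M$, level $M\cap\omega_1$ of the tree falls into classes. A tuple from one class is generic for some Souslin tree, and different classes are mutually generic. A new isomorphism is made to connect these classes without creating cycles. This acyclicity is the analogue, for classes instead of nodes, of the separation property of \cite{KS}.

Section \ref{sec:prelim} fixes the notation. The next three sections develop the property just described, treat the single forcing steps, and provide ground models. The main results are stated in Section \ref{sec:main}. Section \ref{sec:prep} contains the iteration theory and Section \ref{sec:proof} the construction of the model. In the last section we draw consequences, deal with $\dia$, and list open problems.

\section{Preliminaries}\label{sec:prelim}

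\subsection{Trees}

Our trees have a root, height $\omega_1$, countable levels and unique limits. We write $T_\alpha$ for a level, $T\rs C$ for $\bigcup_{\alpha\in C}T_\alpha$, $t\rs\alpha$ for the predecessor of $t$ on level $\alpha$, and $\otimes$ for the levelwise product. A \emph{subtree} is any downward closed subset. A subtree $A$ is \emph{pruned} if it is non-empty and each of its nodes has extensions in $A$ on all higher levels. The \emph{cone} $A(a)$ consists of the nodes of $A$ comparable with $a\in A$. The words ``dense'' and ``open'' refer to forcing with the tree.

A \emph{Souslin tree} is a pruned tree without uncountable chains or antichains. It is \emph{normal} if every node has at least two immediate successors. A Souslin tree remains Souslin in an extension with the same $\omega_1$ unless it acquires an uncountable antichain. Every dense open subset of a Souslin tree contains a level, and therefore \emph{every uncountable subtree of a Souslin tree contains a cone}.

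Clubs are assumed to contain $0$. A \emph{homomorphism} from $A$ to $B$ is a level and order preserving map $A\rs C\to B$, where $C$ is some club. Its \emph{image} is the downward closure of its range; on levels in $C$ this is just the range. The image of a Souslin tree in an Aronszajn tree is Souslin, since antichains can be pulled back.

\subsection{Souslin lines, wipers and algebras}

As in \cite{SF}, a \emph{wiper} on $T\rs C$ is a family of linear orders of the levels $T_\alpha$, $\alpha\in C$, such that for $\alpha<\beta$ in $C$ the restriction map $T_\beta\to T_\alpha$ is monotone and its fibres are ordered like $\Q$. Every Souslin tree has a wiper on some club: pass to a club on which the tree is infinitely branching, order the sets of immediate successors like $\Q$, and proceed lexicographically.

Given a wiper, order the nodes of $T\rs C$ other than the root lexicographically, each node preceding its extensions, and let $L(T)$ be the Dedekind completion with endpoints. Shrinking $C$ does not change $L(T)$. The wiper induces one on each cone $T(u)$, using level $0$ and the levels of $C$ above $u$. If $u\in T\rs C$, then $L(T(u))$ is isomorphic to a closed interval of $L(T)$.

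A \emph{Souslin algebra} is a complete, atomless, c.c.c.\ and $\aleph_0$-distributive Boolean algebra. We use the following standard facts; see \cite[\S\S1--2]{SF}, \cite{DJ} and \cite{To}.

\begin{lm}\label{lm:standard}
\begin{enumerate}[a)]
\item The Souslin lines are, up to isomorphism, the orders $L(T)$ for Souslin trees $T$ with a wiper. Moreover $\RO L(T)\cong\RO T$.
\item The small Souslin algebras are the algebras $\RO T$ for normal, infinitely branching Souslin trees $T$. Normal Souslin trees with isomorphic algebras are isomorphic on a club of levels.
\item A maximal chain of a Souslin algebra is a Souslin line and completely generates a small Souslin algebra. An isomorphism between maximal chains extends to the subalgebras they completely generate.
\item Given a wiper on all levels of a Souslin tree $T$, the sums of initial segments of levels form a maximal chain of $\RO T$ which completely generates $\RO T$.
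\end{enumerate}
\end{lm}

Uniqueness of the Souslin line is a local matter.

\begin{lm}\label{lm:local}
Suppose that $L$ is a Souslin line and every Souslin line has a closed interval isomorphic to $L$. Then all Souslin lines are isomorphic.
\end{lm}
\begin{proof}
In a Souslin line $K$ take a maximal family of pairwise disjoint closed intervals that are isomorphic to $L$ and avoid the endpoints of $K$. Its union is dense, because every non-trivial closed interval of $K$ is a Souslin line. Hence the family is densely ordered without endpoints, and it is countable. So $K$ is the completion of the lexicographic product $\Q\times L$.
\end{proof}

\subsection{Generic nodes}

A \emph{model} is a countable $M\prec H_\theta$ with $\theta$ regular and sufficiently large. We always write $\delta=M\cap\omega_1$. Let $z$ be a node on level $\delta$ of a tree $U\in M$. We say that $z$ \emph{follows} a subtree $X$ if $z\rs\alpha\in X$ for all $\alpha<\delta$. It is \emph{$M$-generic for} a pruned subtree $A\in M$ if it follows $A$ and every subtree $X\in M$ that it follows contains $A(z\rs\gamma)$ for some $\gamma<\delta$. Equivalently, $z$ follows $A$ and every dense open subset of $A$ in $M$ contains some $z\rs\gamma$ with $\gamma<\delta$. We do not require $z\in A$.

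\begin{lm}\label{lm:generic}
Let $A,A'\in M$ be pruned subtrees of $U$.
\begin{enumerate}[a)]
\item $A$ has no uncountable antichain if and only if all nodes of $A_\delta$ are $M$-generic for $A$.
\item Let $z$ be $M$-generic for $A$. Then it is $M$-generic for $A'$ if and only if $A$ and $A'$ have the same cone at some $z\rs\gamma$, $\gamma<\delta$.
\item For $i\le k$ let $h_i\in M$ be a homomorphism between Souslin trees $R_i,R'_i\in M$, and let $h$ be the product map. If $z$ is $M$-generic for $\bigotimes R_i$ and $z'\rs\alpha=h(z\rs\alpha)$ for cofinally many $\alpha<\delta$, then $z'$ is $M$-generic for $\bigotimes R'_i$.
\end{enumerate}
\end{lm}
\begin{proof}
For a), note that a maximal antichain in $M$ is countable just in case every node of $A_\delta$ properly extends one of its members. Part b) is immediate. For c), the image of a cone of $R_i$ is uncountable and so contains a cone of $R'_i$. Thus the image under $h$ of any cone contains a cone, and preimages of dense open sets are dense.
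\end{proof}

\section{Thin trees and decomposed models}\label{sec:thin}

Fix a set $\cS$ of pairwise disjoint pruned trees. A \emph{product tree} is a tree $S_0\otimes\dots\otimes S_n$ with factors in $\cS$, repetitions allowed.

\begin{defi}
A subtree of a product tree $S_0\otimes\dots\otimes S_n$ is \emph{thin} if it is Souslin and for no $i<j$ does its projection to $S_i\otimes S_j$ contain a cone of $S_i\otimes S_j$.
\end{defi}

Souslin subtrees of members of $\cS$ are thin. So are cones and coordinate projections of thin trees. A thin tree remains thin as long as it remains Souslin.

For a model $M\ni\cS$ let $\Omega=\bigcup\{T_\delta\mid T\in\cS\cap M\}$. The \emph{basic sets} are the sets $\{x\in T_\delta\mid x>s\}$ with $T\in\cS\cap M$ and $s\in T\rs\delta$. A \emph{tuple} is a non-empty finite sequence from $\Omega$, regarded as a node of a product tree in $M$. It \emph{lies in} a set if all its coordinates do.

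\begin{defi}
An equivalence relation $E$ on $\Omega$ \emph{decomposes} $M$ if
\begin{enumerate}
\item[(D1)] the members of $\cS$ are Souslin and every basic set meets at least two classes;
\item[(D2)] whenever $Z_0,\dots,Z_k$ are distinct classes and $z_i$ is a tuple lying in $Z_i$, there are thin trees $R_i\in M$ such that the concatenation $z_0\dots z_k$ is $M$-generic for $R_0\otimes\dots\otimes R_k$.
\end{enumerate}
\end{defi}

\begin{lm}\label{lm:basic}
Let $E$ decompose $M$.
\begin{enumerate}[a)]
\item In (D2) one may take for $R_i$ any thin tree in $M$ for which $z_i$ is $M$-generic.
\item A tuple that follows a thin tree in $M$ lies in one class.
\item $x\mathrel{E}y$ if and only if $(x,y)$ is not $M$-generic for its full product tree.
\item Let $R\in M$ be a Souslin subtree of a product tree. If each node of $R_\delta$ lies in one class, then $R$ is thin. This uses only (D1).
\end{enumerate}
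\end{lm}
\begin{proof}
Part a) follows from Lemma \ref{lm:generic}.b). In particular an inequivalent pair is generic for its full product tree, so that any subtree in $M$ which it follows contains a cone. This gives b) and half of c). An equivalent pair follows a thin tree in $M$, which gives the other half. For d), if a projection of $R$ to two coordinates contains a cone, then it contains one in $M$. By (D1) this cone has an inequivalent pair on level $\delta$, and that pair is the projection of a node of $R_\delta$.
\end{proof}

By c) there is at most one such $E$. If it exists, we call $M$ \emph{decomposed} and write $E_M$ for it. An equivalence relation ${\approx}\supseteq E_M$ on $\Omega$ is \emph{ample} if it has at least two classes and the intersection of any $\approx$-class with any basic set meets infinitely many $E_M$-classes. Ample relations will serve as bounds on the merging of classes.

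\begin{lm}\label{lm:image}
Let $M$ be decomposed, and let $T\in M$ be an Aronszajn tree, disjoint from the members of $\cS$, which is the image of a thin tree. Then $E_M$ extends to a relation that decomposes $M$ with respect to $\cS\cup\{T\}$, and every ample relation extends to an ample relation.
\end{lm}
\begin{proof}
Choose in $M$ a thin tree $R$ and a homomorphism $g$ on $R$ with image $T$. Then $T$ is Souslin and $T_\delta=g''R_\delta$. For $r\in R_\delta$ put $g(r)$ into the class in which $r$ lies. This is unambiguous: if $r$ and $r'$ lie in different classes, then $rr'$ is generic for $R\otimes R$, so $(g(r),g(r'))$ is generic for $T\otimes T$ and $g(r)\ne g(r')$.

Given $u\in T\rs\delta$, pick $a\in R\cap M$ with $g(a)\ge u$. The first coordinates of $R(a)$ cover a cone in $M$. Every member of the corresponding basic set is thus equivalent to a node of $T_\delta$ above $u$. This gives (D1) and the claim on ample relations.

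For (D2), replace each $T$-coordinate of $z_i$ by a $g$-preimage in $R_\delta$, and apply (D2) for $\cS$ to get thin trees $R'_i$. Passing to cones, we may assume that the relevant subtuples of all nodes of $R'_i$ belong to $R$. Applying $g$ to these subtuples is a homomorphism on $R'_i$. Its image $R_i$ is thin by Lemma \ref{lm:basic}.d), and $z_0\dots z_k$ is generic for $\bigotimes R_i$ by Lemma \ref{lm:generic}.c).
\end{proof}

\begin{defi}
Let $M$ be decomposed and let $G$ be generic over $V$ for a forcing in $M$. We call $M[G]$ a \emph{faithful extension} of $M$ if it has the same ordinals as $M$, it is decomposed, and every tuple that is $M$-generic for a thin tree in $M$ is $M[G]$-generic for that tree.
\end{defi}

In this situation $\omega_1$ is preserved, $M[G]\cap V=M$, the set $\Omega$ is unchanged, and $E_M\subseteq E_{M[G]}$. The thin trees in $M$ remain thin by Lemma \ref{lm:generic}.a). Hence faithfulness is transitive.

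Let $\Sp(T)$ be the poset of finite partial maps $T\to\omega$ that are injective on chains. If $T$ is Aronszajn, then $\Sp(T)$ is c.c.c.\ and specialises $T$ \cite{BMR}. The next lemma adapts the preservation criterion in \cite[\S3]{Kr} to products that need not be c.c.c.

\begin{lm}\label{lm:special}
Let $M$ be decomposed and let $T\in M$ be a pruned Aronszajn tree to which no finite product of thin trees adds a cofinal branch. If $G$ is $\Sp(T)$-generic, then $M[G]$ is a faithful extension of $M$ and $E_{M[G]}=E_M$.
\end{lm}
\begin{proof}
By the c.c.c., $M[G]$ has no new ordinals. It suffices to show that a tuple $z$ which is $M$-generic for a product $A\in M$ of thin trees remains generic for $A$. Let $\dot X\in M$ name a subtree of $A$. The set
$$D=\{(a,p)\mid p\Vdash a\notin\dot X\text{ or }p\Vdash A(a)\subseteq\dot X\}$$
is dense and open in $A\times\Sp(T)$. Let $D^*\in M$ be the open set of those $a$ for which $\{p\mid(a,p)\in D\}$ is predense.

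Let $H$ be any $A$-generic branch. In $V[H]$ the pruned tree $T$ has no cofinal branch, so $\omega_1$ is preserved and $\Sp(T)$ is c.c.c. The dense set of all $p$ with $(a,p)\in D$ for some $a\in H$ thus contains a countable maximal antichain. A single $a\in H$ serves for all its members, and then $a\in D^*$. So $D^*$ is dense and contains some $z\rs\gamma$, $\gamma<\delta$. In $V[G]$ we have $z\rs\gamma\notin X$ or $A(z\rs\gamma)\subseteq X$.
\end{proof}

\section{Generic isomorphisms of wipers}\label{sec:iso}

Let $S$ and $T$ be Souslin trees with wipers on the same club $C$. A condition in $Q=Q(S,T)$ is a tree isomorphism $p:S\rs c_p\to T\rs c_p$ that preserves the orders of the levels, where $c_p\subseteq C$ is closed, contains $0$ and has a maximum $\alpha_p$. The order is end-extension. We identify maps with their graphs.

Let $F$ be a finite set of pairs from one level of $S\otimes T$ above $\alpha_p$. We say that $p$ \emph{supports} $F$ if the restrictions of these pairs to level $\alpha_p$ are distinct and belong to $p$.

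\begin{lm}\label{lm:extend}
If $p$ supports $F\subseteq S_\gamma\times T_\gamma$ and $\beta\in C$ satisfies $\alpha_p<\beta\le\gamma$, then some $q\le p$ with $c_q=c_p\cup\{\beta\}$ contains the restrictions to level $\beta$ of all pairs in $F$.
\end{lm}
\begin{proof}
For $s\in S_{\alpha_p}$ the extensions of $s$ and of $p(s)$ on level $\beta$ form two copies of $\Q$. We need an isomorphism between them with at most one prescribed value.
\end{proof}

So, provided that $\omega_1$ is preserved, $Q$ adds an isomorphism of the wipers on a club, and hence an isomorphism $L(S)\cong L(T)$.

\begin{prp}\label{prp:iso}
Let $M$ be decomposed, $\approx$ ample and $S\in\cS\cap M$. Let $T\in M$ be a Souslin tree which is the image of a thin tree, and let the wipers belong to $M$. Then every $p\in Q(S,T)\cap M$ has an extension forcing that $M[G]$ is a faithful extension of $M$ and $E_{M[G]}\subseteq{\approx}$.
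\end{prp}

The proof occupies the rest of the section. By Lemma \ref{lm:image} we may add a disjoint copy of $T$ to $\cS$, as the conclusion for the larger family implies that for the smaller. So assume that $S$ and $T$ are distinct members of $\cS$, and let $E=E_M$.

We regard a set $F\subseteq S_\delta\times T_\delta$ as a multigraph on the $E$-classes, with $(x,y)$ as an edge between the classes of $x$ and $y$. It is a \emph{forest} if it has no cycles; loops and double edges count as cycles.

Let $A$ be a product of thin trees. A \emph{pattern} for $A$ is a set $\Pi$ of pairs $(m,n)$, where $m$ is an $S$-coordinate and $n$ is a $T$-coordinate of $A$. For $a\in A$ put $\Pi(a)=\{(a(m),a(n))\mid(m,n)\in\Pi\}$. We say that $a$ \emph{fits} $p$ if $\hgt a\ge\alpha_p$ and $\Pi(a\rs\alpha_p)\subseteq p$. In the extension by a $Q$-generic $G$ define the subtree
$$A^\Pi=\{a\in A\mid\text{for each $p\in G$ some $a'\ge a$ in $A$ fits }p\}.$$
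If $\omega_1$ is preserved, then $A^\Pi$ is empty or pruned, since $G$ is a chain of length $\omega_1$ and levels are countable. Note that $A^\varnothing=A$.

\begin{defi}
A \emph{configuration} for a forest $F$ is a triple $(A,\Pi,z)$ such that
\begin{enumerate}[(i)]
\item $A=R_0\otimes\dots\otimes R_k$ with thin trees $R_i\in M$, and $\Pi$ is a pattern for $A$;
\item $z=z_0\dots z_k$, where $z_i$ is $M$-generic for $R_i$ and the $z_i$ lie in distinct classes $Z_0,\dots,Z_k$;
\item $\Pi(z)\subseteq F$, and no path in $F\setminus\Pi(z)$ joins two of $Z_0,\dots,Z_k$.
\end{enumerate}
\end{defi}

\begin{lm}\label{lm:key}
Let $p\in Q\cap M$ support the finite forest $F$, let $(A,\Pi,z)$ be a configuration for $F$, and let $\dot X\in M$ name a subtree of $A$. Then there are $\gamma<\delta$ and $q\le p$ in $M$ supporting $F$ such that either
\begin{enumerate}[(1)]
\item $q$ forces $z\rs\gamma\notin\dot X$, or
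\item $q$ forces that all nodes of $A^\Pi$ extending $z\rs\gamma$ belong to $\dot X$.
\end{enumerate}
\end{lm}
\begin{proof}
Let $F'=F\setminus\Pi(z)$. By (iii) we can list the remaining classes incident with $F'$ as $Z_{k+1},\dots,Z_l$ so that each is joined to earlier classes by at most one edge of $F'$, its \emph{entry edge}. Every edge of $F'$ is then an entry edge.

For $j\le l$ let the tuple $w_j$ consist of $z_j$, if $j\le k$, and of one further coordinate for each end in $Z_j$ of an edge of $F'$. By (D2), $w=w_0\dots w_l$ is generic for a product $W=W_0\otimes\dots\otimes W_l$ of thin trees in $M$. Extend $\Pi$ to a pattern $\Pi'$ for $W$ by adding the pair of new coordinates of each edge of $F'$. Thus $\Pi'(w)=F$.

We choose a projection $e_j$ on each $W_j$. For $j\le k$ it is the projection to the coordinates of $z_j$. Passing to a cone of $W_j$, we may assume that it maps into $R_j$. For $j>k$ it is the projection to the coordinate of the entry edge, or to any one coordinate if there is no entry edge, and $R_j\in\{S,T\}$ denotes its target. In each case $e_j(w_j)$ is generic for $R_j$. Let $e:W\to A$ be the projection given by $e_0,\dots,e_k$. Using $\Pi'$, define
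$$B=\{v\in W\mid v\text{ fits no $q\le p$ with }q\Vdash e(v)\notin\dot X\}.$$
This is a subtree in $M$. If $w\rs\gamma\notin B$ for some $\gamma<\delta$, then a witness $q\in M$ supports $F$ and satisfies (1). So assume that $w$ follows $B$.

Choose $\gamma_{l+1}\in(\alpha_p,\delta)$ with $W(w\rs\gamma_{l+1})\subseteq B$. Then choose successively $\gamma_l<\dots<\gamma_0$ in $C\cap(\gamma_{l+1},\delta)$ such that
\begin{equation}\label{eq:lift}
R_j\big(e_j(w_j)\rs\gamma_j\big)\subseteq e_j''\,W_j(w_j\rs\gamma_{j+1}).\tag{$*$}
\end{equation}
This is possible because the right-hand side is a subtree in $M$ followed by $e_j(w_j)$. By Lemma \ref{lm:extend} there is $q\le p$ in $M$ that supports $F$ and has $\gamma_l,\dots,\gamma_0\in c_q$. We claim that (2) holds with $\gamma=\gamma_0$.

Otherwise some $q'\le q$ forces $a\in A^\Pi\setminus\dot X$ for a node $a\ge z\rs\gamma_0$. We may assume that $\beta:=\alpha_{q'}\ge\hgt a$. By the definition of $A^\Pi$ there is $a'=a'_0\dots a'_k\ge a$ in $A_\beta$ with $\Pi(a')\subseteq q'$.

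By recursion on $j\le l$ we use \eqref{eq:lift} to pick $v_j\in W_j$ on level $\beta$, above $w_j\rs\gamma_{j+1}$. For $j\le k$ we require $e_j(v_j)=a'_j$. If $j>k$ and there is no entry edge, we require nothing more. Otherwise the entry edge joins $Z_j$ to some $Z_i$ with $i<j$. Let $x$ be the coordinate of $v_i$ belonging to this edge, and let $y$ be $q'(x)$ or $q'^{-1}(x)$, as appropriate. Now $v_i$ extends $w_i\rs\gamma_j$, because $\gamma_{i+1}\ge\gamma_j$. Since $\gamma_j\in c_q$ and $q$ supports $F$, the node $y$ extends $e_j(w_j)\rs\gamma_j$. So we can require $e_j(v_j)=y$.

The node $v=v_0\dots v_l$ fits $q'$, and $q'$ forces $e(v)=a'\notin\dot X$. Hence $v\notin B$, although $v\in W(w\rs\gamma_{l+1})$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prp:iso}]
We build conditions $p=p_0\ge p_1\ge\dots$ in $M$ with heights cofinal in $\delta$, and finite forests $\varnothing=F_0\subseteq F_1\subseteq\dots$ consisting of $\approx$-equivalent pairs, such that $p_n$ supports $F_n$. We interleave two kinds of steps.

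First, every $x\in S_\delta$ is put into some $\dom F_n$. If it is not yet there, extend $p_n$ to $p_{n+1}$, still supporting $F_n$, at whose top level $x$ is separated from all members of $\dom F_n$. By ampleness there is $y\approx x$ in $T_\delta$ above $p_{n+1}(x\rs\alpha_{p_{n+1}})$ whose $E$-class neither contains $x$ nor is incident with $F_n$. Add the edge $(x,y)$. The nodes of $T_\delta$ are treated symmetrically.

Second, each of the countably many $(A,\Pi,z,\dot X)$ is considered infinitely often. We apply Lemma \ref{lm:key} to it whenever $(A,\Pi,z)$ is a configuration for the current forest.

Then $F=\bigcup F_n$ is a forest and a bijection $S_\delta\to T_\delta$. By uniqueness of limits it is order preserving, so $q=F\cup\bigcup p_n$ is a condition. A configuration for $F$ is a configuration for almost all $F_n$, so the second kind of step has dealt with it. Let $G\ni q$ be generic.

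\emph{Genericity of $q$.} Let $D\in M$ be dense in $Q$. Let $\dot X$ name the set of nodes of $S$ of height less than $\min\{\alpha_r\mid r\in\dot G\cap D\}$, and consider a configuration $(S,\varnothing,x)$. Alternative (2) is impossible. By (1) there is $r\in G\cap D$ with $\alpha_r<\delta$. It is an initial segment of some $p_n$, so $r\in M$. Thus $M[G]$ has the same ordinals as $M$.

\emph{Configurations.} Let $(A,\Pi,z)$ be a configuration for $F$. Each member of $G\cap M[G]$ is fitted by all sufficiently long proper restrictions of $z$. So $z$ follows $A^\Pi$, by elementarity. Lemma \ref{lm:key} now gives:
\begin{equation}\label{eq:conf}
z\text{ is $M[G]$-generic for }A^\Pi.\tag{$**$}
\end{equation}
With $k=0$ and $\Pi=\varnothing$ this says that tuples generic for thin trees in $M$ remain generic. In particular the members of $\cS$ remain Souslin.

\emph{The new decomposition.} Let $E'$ be the equivalence relation generated by $E$ and $F$. It is contained in $\approx$, so it satisfies (D1). To verify (D2), let $u_0,\dots,u_m$ be tuples lying in distinct $E'$-classes. For each $i$ take a finite connected subgraph of $F$ containing the $E$-classes met by $u_i$. List the coordinates of $u_i$ and the ends of the edges of this subgraph in a tuple $z^i$, arranged in blocks according to $E$-classes. By (D2) for $E$ we obtain a configuration $(A_i,\Pi_i,z^i)$, where $\Pi_i$ has one pair for each of these edges. The concatenation of these configurations is again a configuration for $F$, and its tree $A^\Pi$ is $\bigotimes A_i^{\Pi_i}$. By \eqref{eq:conf}, $z^0\dots z^m$ is $M[G]$-generic for this product.

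Take $\gamma<\delta$ so large that the edges in each $\Pi_i(z^i)$ have distinct restrictions to level $\gamma$. We claim that $R_i^*=A_i^{\Pi_i}(z^i\rs\gamma)$ is thin. Let $a$ be a node of $R_i^*$ on level $\delta$. It fits $q$, so the pairs of $\Pi_i$ yield edges of $F$, which are distinct by the choice of $\gamma$. Each block of $a$ belongs to a thin tree in $M$, so it is $M$-generic for that tree and lies in one $E$-class. The pattern $\Pi_i$ connects the blocks. If two of them lay in the same class, a path between them would give a non-trivial closed walk in $F$ without repeated edges. This is impossible in a forest. For the same reason no path in $F\setminus\Pi_i(a)$ joins two of their classes. Hence $(A_i,\Pi_i,a)$ is a configuration, and $a$ is $M[G]$-generic for $R_i^*$ by \eqref{eq:conf}. Moreover $a$ lies in one $E'$-class. The claim follows from Lemmas \ref{lm:generic}.a) and \ref{lm:basic}.d).

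Finally, project $R_i^*$ to the coordinates of $u_i$. By Lemma \ref{lm:generic}.c) the resulting thin trees witness (D2) for $u_0,\dots,u_m$.
\end{proof}

\section{Rich families}\label{sec:rich}

\begin{defi}
A decomposed model is \emph{rich} if every basic set meets infinitely many classes. A non-empty family $\cS$ is \emph{rich} if, for all sufficiently large regular $\theta$, every element of $H_\theta$ belongs to a rich model $M\prec H_\theta$.
\end{defi}

Recall that a normal Souslin tree $S$ is \emph{free} if $S(s_0)\otimes\dots\otimes S(s_k)$ is Souslin for all distinct $s_0,\dots,s_k$ on one level.

\begin{lm}\label{lm:free}
If $S$ is free, then $\{S\}$ is rich.
\end{lm}
\begin{proof}
Equality decomposes every model containing $S$. Indeed, a tuple of distinct nodes of $S_\delta$ lies in a Souslin cone belonging to the model, so it is generic for its product tree. Now apply Lemma \ref{lm:generic}.c) to the maps from $S$ onto the diagonals of its powers, which are thin.
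\end{proof}

This example suffices for a model with one Souslin line. To obtain a big Souslin algebra as well, we use a variant of Jech's forcing for a Souslin mess \cite{Je}. Assume {\sf GCH}, and write $=^*$ for equality at all but finitely many places.

A condition in $\J$ is a non-empty countable set $p\subseteq\Q^{d_p}$ such that
\begin{enumerate}[(i)]
\item $d_p\subseteq\omega_2$ is countable and $d_p\cap\omega_1$ is an ordinal;
\item $p$ is closed under finite changes;
\item if $x,y\in p$ and $x\rs\omega_1=^*y\rs\omega_1$, then $x=^*y$.
\end{enumerate}
Let $q\le p$ if $d_q\supseteq d_p$ and $p=\{x\rs d_p\mid x\in q\}$. A condition can be extended to any larger domain satisfying (i), by using all functions of finite support on the new part.

A \emph{thread} through a decreasing sequence $(p_n)$ is a function on $\bigcup d_{p_n}$ whose restriction to each $d_{p_n}$ lies in $p_n$. Choose countably many threads that together extend all members of all $p_n$. Keep just one from each group of threads that almost agree on $\omega_1$, and close under finite changes. By (ii) and (iii) the result is a lower bound, so $\J$ is $\sigma$-closed. Among any $\aleph_2$ conditions there are two, $p$ and $q$, with $d_p\cap\omega_1=d_q\cap\omega_1$ and the same restriction to $d_p\cap d_q$. The unions of compatible $x\in p$ and $y\in q$ form a common extension. So $\J$ is $\aleph_2$-c.c.\ and preserves cardinals and {\sf GCH}.

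For countable $d\subseteq\omega_2$ let $F_d=\{x\rs d\mid x\in p\}$, where $p$ is any condition in the generic filter with $d\subseteq d_p$. For $\omega_1\le\nu<\omega_2$ fix in the ground model a continuous increasing sequence of countable sets $d^\nu_\alpha$ with union $\nu$, such that $d^\nu_0=\varnothing$ and $d^\nu_\alpha\cap\omega_1=\alpha$. Let $S^\nu$ be the normal tree whose level $\alpha$ is $F_{d^\nu_\alpha}$, ordered by inclusion. We regard these trees as disjoint.

\begin{prp}\label{prp:mess}
$\J$ forces that $\{S^\nu\mid\omega_1\le\nu<\omega_2\}$ is rich.
\end{prp}
\begin{proof}
Let $N$ be a model containing a given name, a given condition $p_0$ and the sequence of the $d^\nu_\alpha$. We build a decreasing sequence $(p_n)$ in $N$ that meets all dense sets in $N$, together with threads $z_i$, $i<\omega$. At each stage only finitely many threads have been started. Using (ii), we arrange that distinct threads differ at infinitely many countable ordinals. We also let every member of every $p_n$ be extended by infinitely many threads.

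In addition we treat every $\nu\in N$, every sequence of distinct indices $i_0,\dots,i_k$, and every name $\dot X\in N$ for a subtree of $(S^\nu)^{k+1}$, as follows. Extend the current condition to $p$ with $d_p\cap\nu=d^\nu_\alpha$ for some $\alpha$, and let $x_j\in p$ be the current approximation to $z_{i_j}$. If $p$ forces the cone at $(x_j\rs\nu)_j$ into $\dot X$, do nothing. Otherwise some $p'\le p$ in $N$ forces a node $(u_j)_j\ge(x_j\rs\nu)_j$ out of $\dot X$, where each $u_j$ is a restriction of some $y_j\in p'$. By (iii), $y_j\rs d_p$ differs from $x_j$ at finitely many places, all outside $\nu$. Correct $y_j$ at these places and use it as the next approximation.

The finite changes of the threads form a condition below all $p_n$. Let $G$ be a generic filter containing it, and let $M=N[G]$. For $\nu\in N$ we have $d^\nu_\delta=N\cap\nu$, and the nodes of $S^\nu_\delta$ are the functions $(z_i+\sigma)\rs\nu$ with $\sigma\in N$ of finite support. By construction, $(z_{i_j}\rs\nu)_j$ is $M$-generic for $(S^\nu)^{k+1}$. Translation by $\sigma$ is an automorphism of $S^\nu$ in $M$. So all nodes of $S^\nu_\delta$ are generic, and $S^\nu$ is Souslin.

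Call two members of $\Omega$ equivalent if they come from the same thread. Every basic set meets infinitely many classes. Given tuples from the classes of $z_{i_0},\dots,z_{i_k}$, choose $\nu\in N$ above the indices of all trees involved. The $j$-th tuple is the value at $z_{i_j}\rs\nu$ of a homomorphism on $S^\nu$ of the form $u\mapsto((u+\sigma_m)\rs\mu_m)_m$. This homomorphism lies in $M$ and is defined on the club where $d^\nu_\alpha\cap\mu_m=d^{\mu_m}_\alpha$ for all $m$. Its image is thin by Lemma \ref{lm:basic}.d), and (D2) follows from Lemma \ref{lm:generic}.c). So $M$ is rich, and a density argument finishes the proof.
\end{proof}

\section{Statement of the main results}\label{sec:main}

\begin{thm}\label{thm:main}
Assume $2^{\aleph_0}=\aleph_1$ and $2^{\aleph_1}=\aleph_2$. Let $\cS$ be a rich family, for instance one consisting of a single free Souslin tree. Then there is a cardinal preserving forcing extension in which
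\begin{enumerate}[a)]
\item all members of $\cS$ are Souslin;
\item there is exactly one Souslin line up to isomorphism;
\item every pruned Aronszajn tree is special or has a Souslin subtree.
\end{enumerate}
\end{thm}

\begin{thm}\label{thm:big}
If {\sf ZFC} is consistent, then so is {\sf ZFC} together with the following: there is exactly one Souslin line up to isomorphism, there are both small and big Souslin algebras, and every Souslin algebra is chain homogeneous.
\end{thm}

The second theorem is a quick consequence of the first.

\begin{proof}[Proof of Theorem \ref{thm:big} from Theorem \ref{thm:main}]
Force with $\J$ over a model of {\sf GCH} and apply Theorem \ref{thm:main} to the family of Proposition \ref{prp:mess}. By Lemma \ref{lm:standard} it only remains to find a big Souslin algebra in the final model. Order $\mathbb F=\bigcup_{\nu,\alpha}F_{d^\nu_\alpha}$ by reverse inclusion and let $\B=\RO\mathbb F$. Clearly $\B$ is atomless.

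Any $\aleph_1$ members of $\mathbb F$ have extensions in a single tree $S^\nu$. As this tree is Souslin, $\B$ is c.c.c. Given countably many maximal antichains of $\mathbb F$, the domains of all their members are therefore contained in one set $d=d^\nu_\alpha$. The maximal antichain $F_d$ is a common refinement, so $\B$ is $\aleph_0$-distributive.

Every element of $\B$ is a sum of countably many members of $\mathbb F$. So any $\aleph_1$ elements are fixed by the non-trivial automorphism that adds $1$ at a sufficiently large coordinate. They cannot completely generate $\B$.
\end{proof}

\section{Final preparations}\label{sec:prep}

Let $\cS$ be rich. Call a forcing \emph{admissible} if it is trivial, or is $\Sp(T)$ with $T$ as in Lemma \ref{lm:special}, or is $Q(S,T)$ with $S\in\cS$ and $T$ a Souslin tree which is the image of a thin tree. Let $(P_\xi,\dot Q_\xi)$ be a countable support iteration of length $\lambda$ in which each $\dot Q_\xi$ is forced to be admissible.

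We have not shown that the iterands are proper, so we cannot quote the usual preservation theorems. We adapt the proof of the properness extension lemma (see \cite{Ab}) and that of the preservation of Souslin trees \cite{AS93,Mi}. A labelling fixed in advance keeps the classes from all merging at limit stages.

\begin{prp}\label{prp:iteration}
Let $N$ be a rich model containing the iteration. Every $p\in P_\lambda\cap N$ has an extension forcing that $N[G_\lambda]$ is a faithful extension of $N[G_\xi]$ for all $\xi\le\lambda$ in $N$. Consequently $P_\lambda$ preserves $\omega_1$, and a tree that is thin in some $V[G_\xi]$ is thin in $V[G_\lambda]$.
\end{prp}
\begin{proof}
Let $\Lambda$ be the countable set of functions $N\cap(\lambda+1)\to\omega$ of finite support. As $N$ is rich, there is a map $\ell:\Omega\to\Lambda$ that is constant on $E_N$-classes and takes every value on every basic set. For $\xi\le\lambda$ in $N$ let $x\sim_\xi y$ if $\ell(x)$ and $\ell(y)$ agree at all places $\ge\xi$. These relations increase with $\xi$, and every basic set meets infinitely many classes of each.

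For $\eta\le\lambda$ in $N$ call $G_\eta$ \emph{good} if $N[G_\eta]$ is a faithful extension of $N[G_\xi]$ for all $\xi\le\eta$ in $N$, and its decomposing relation $E_\eta$ is contained in $\sim_\eta$. The trivial filter $G_0$ is good. We prove the following by induction on $\eta\in N$.
\begin{quote}
Let $\xi\le\eta$ be in $N$ and let $\dot p$ be a $P_\xi$-name. Suppose that $q\in P_\xi$ forces that $G_\xi$ is good, $\dot p\in P_\eta\cap N$ and $\dot p\rs\xi\in G_\xi$. Then some $q^+\in P_\eta$ with $q^+\rs\xi=q$ forces that $G_\eta$ is good and $\dot p\in G_\eta$.
\end{quote}
We may assume $\xi<\eta$. If $\eta=\zeta+1$, the induction hypothesis reduces the claim to the case $\xi=\zeta$. For good $G_\zeta$ the relation $\sim_{\zeta+1}$ is ample for $N[G_\zeta]$, because $E_\zeta\subseteq{\sim_\zeta}$ and the label at place $\zeta$ can be varied freely. So Lemma \ref{lm:special} or Proposition \ref{prp:iso} supplies $q^+(\zeta)$.

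Let $\eta$ be a limit, and let $\xi=\xi_0<\xi_1<\dots$ be cofinal in $N\cap\eta$. Enumerate as $D_n$ the dense open subsets of $P_\eta$ in $N$. Enumerate as $(z_n,\dot X_n)$ the pairs of a tuple and a $P_\eta$-name in $N$ for a subtree of its product tree. Starting from $q_0=q$ and $\dot p_0=\dot p$, we construct $q_n\in P_{\xi_n}$ and $P_{\xi_n}$-names $\dot p_n$ that satisfy the hypothesis of the claim at $\xi_n$.

Work in $V[G_{\xi_n}]$ with $q_n\in G_{\xi_n}$. Choose $p'\le p_n$ in $D_n\cap N$ with $p'\rs\xi_n\in G_{\xi_n}$, and consider the subtree
$$B_n=\{a\mid\text{no $r\le p'$ with $r\rs\xi_n\in G_{\xi_n}$ forces }a\notin\dot X_n\}\in N[G_{\xi_n}].$$
If $z_n$ follows $B_n$, put $p_{n+1}=p'$. Otherwise let $p_{n+1}\in N$ be a condition $r$ witnessing $z_n\rs\gamma\notin B_n$ for some $\gamma<\delta$. These choices are possible by elementarity, since $N[G_{\xi_n}]\cap V=N$. Back in $V$, the induction hypothesis for $q_n$ and $\dot p_{n+1}\rs\xi_{n+1}$ gives $q_{n+1}$.

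Let $q^+=\bigcup q_n$, and let $G_\eta\ni q^+$ be generic. The $p_n$ decrease, so $p_n\rs\xi_m\in G_{\xi_m}$ for all $m$. As the support of $p_n$ is contained in $N$, we get $p_n\in G_\eta$. In particular $N[G_\eta]$ has no new ordinals. If $z_n$ follows $X_n$, then it follows $B_n$, and $B_n\subseteq X_n$. Therefore:
\begin{quote}
$(\dagger)$ A tuple that is $N[G_{\xi_n}]$-generic for a fixed tree for all large $n$ is $N[G_\eta]$-generic for it.
\end{quote}
All $G_{\xi_n}$ are good. So by $(\dagger)$, tuples generic for thin trees at earlier stages remain generic, and these trees remain thin.

Let $E$ be the increasing union of the $E_{\xi_n}$. It is contained in $\sim_\eta$, so (D1) holds. Tuples $u_0,\dots,u_k$ lying in distinct $E$-classes lie in distinct $E_{\xi_n}$-classes for all $n$ from some $m$ on. Choose thin trees $R_i\in N[G_{\xi_m}]$ for them by (D2). For $n\ge m$ each $u_i$ is $N[G_{\xi_n}]$-generic for $R_i$, so $u_0\dots u_k$ is $N[G_{\xi_n}]$-generic for $\bigotimes R_i$ by Lemma \ref{lm:basic}.a). Now $(\dagger)$ gives (D2) for $E$. Thus $G_\eta$ is good, and the induction is complete.

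The last sentence of the proposition follows because any given condition and name lie in a rich model.
\end{proof}

The next argument is the usual one for proper iterations \cite{Ab}. It needs generic conditions only for rich models.

\begin{lm}\label{lm:cc}
Assume {\sf CH} and $\lambda\le\omega_2$. Then $P_\lambda$ is $\aleph_2$-c.c., and it forces {\sf CH} if $\lambda<\omega_2$.
\end{lm}
\begin{proof}
We use induction on $\lambda$. Admissible forcings have size at most $\aleph_1$ under {\sf CH}, so we may take the iterands to be orders on subsets of $\omega_1$.

Let $0<\lambda<\omega_2$. Let $h:N\to N'$ be an isomorphism of rich models that fixes the iteration and a surjection $\omega_1\to\lambda$. Then $N\cap\lambda=N'\cap\lambda$ is fixed pointwise. Suppose that $G_\lambda$ contains an $N$-generic condition. We claim that $r\in G_\eta\cap N$ implies $h(r)\in G_\eta$, by induction on $\eta\le\lambda$ in $N$. At limits this holds because the support of $h(r)$ is contained in $N\cap\eta$. If $\eta=\zeta+1$, then some $r'\in G_\zeta\cap N$ forces $r(\zeta)=\beta$ for some $\beta\in N\cap\omega_1$. Then $h(r')\in G_\zeta$ forces $h(r)(\zeta)=\beta$, and the claim follows.

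By {\sf CH} there are only $\aleph_1$ isomorphism types of countable structures with finitely many constants. Given $\aleph_2$ conditions, place each in a rich model. Some isomorphism as above carries one condition to another, and these two are compatible by the claim and Proposition \ref{prp:iteration}. In the same way, given $p$ and $\aleph_2$ names for reals, some isomorphism fixes $p$ and carries one name to another. By the claim, an extension of $p$ forces these two names to be equal. So {\sf CH} is forced.

For $\lambda=\omega_2$ apply the $\Delta$-system lemma to the supports, and use the chain condition of an initial segment containing the root.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

\subsection{The iteration}

Fix $S\in\cS$ with a wiper on a club $C_S$. We define a countable support iteration of length $\omega_2$. At each stage a bookkeeping device proposes one of the following tasks, coded by a subset of $\omega_1$:
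\begin{enumerate}[(1)]
\item a tree $T$, with the forcing $\Sp(T)$;
\item a tree $T$ with a wiper on a club $C\subseteq C_S$, with the forcing $Q(S,T)$, where $S$ carries the restriction of its fixed wiper.
\end{enumerate}
We use the proposed forcing if it is admissible, and the trivial forcing otherwise.

By Proposition \ref{prp:iteration} and Lemma \ref{lm:cc}, cardinals are preserved and a tree that is thin at some stage is thin at all later stages. In particular a) holds. Since $2^{\aleph_1}=\aleph_2$, the chain condition shows inductively that each $P_\xi$ has a dense subset of size at most $\aleph_2$, and so at most $\aleph_2$ nice names for subsets of $\omega_1$. Every subset of $\omega_1$ in the final model $V[G]$ appears at an intermediate stage. So we can arrange that every task in $V[G]$ is proposed, up to isomorphism, at cofinally many stages.

\subsection{Non-special trees}

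Let $T$ be a pruned, non-special Aronszajn tree in $V[G]$. We show that there is a homomorphism from $S$ to $T$. Its image is Souslin, so this proves c).

At some stage $\xi$ the forcing $\Sp(T)$ was proposed and found inadmissible. So in $V[G_\xi]$ there are thin trees $R_0,\dots,R_k$ whose product $A$ adds a cofinal branch $\dot b$ to $T$. Passing to cones, we may assume that the root forces this. Give each $R_i$ a wiper on a subclub of $C_S$. As $R_i$ stays thin, there are stages $\xi<\eta_0<\dots<\eta_k$ such that $Q(S,R_i)$ is used at $\eta_i$. Let $f_i$ be the generic isomorphism, and let $h_i=(f_0,\dots,f_i)$, a homomorphism from $S$ to $R_0\otimes\dots\otimes R_i$.

We claim that for every dense open $D\subseteq R_0\otimes\dots\otimes R_i$ in $V[G_\xi]$, the preimage of $D$ under $h_i$ is dense in $S$. This is clear for $i=0$. For $i>0$ work in $V[G_{\eta_i}]$, and let $p\in Q(S,R_i)$ and $s\in S$. Extending both, we may assume $\hgt s=\alpha_p$. The set
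$$D'=\{a\in R_0\otimes\dots\otimes R_{i-1}\mid(a,r)\in D\text{ for some }r\ge p(s)\}$$
is dense, open and in $V[G_\xi]$. By induction there is $s'>s$ with $h_{i-1}(s')\in D'$. We may take its height in the club of the wiper of $R_i$. Let $r$ be a witness. Lemma \ref{lm:extend} gives $q\le p$ with $q(s')=r$, and $q$ forces $h_i(s')\in D$. This proves the claim.

Apply the claim to the sets $D_\alpha$ of nodes of $A$ that decide the node of $\dot b$ on level $\alpha$. Since $S$ is Souslin, there is a club of limit ordinals $\beta$ such that $h_k(s)\in D_\alpha$ for all $s\in S_\beta$ and $\alpha<\beta$. By uniqueness of limits, $h_k(s)$ then decides the node of $\dot b$ on level $\beta$. Call this node $g(s)$. Then $g$, with the root sent to the root, is the desired homomorphism.

\subsection{Uniqueness of the line}

In $V[G]$ the order $L=L(S)$ is a Souslin line. Let $K$ be any Souslin line, and write $K\cong L(T)$ for a Souslin tree $T$ with a wiper. We have just found a homomorphism $g$ from $S$ to $T$. We may assume that $g$ and the wiper are defined on the same subclub $C$ of $C_S$. The image of $g$ contains a cone $T(u)$ with $u\in T\rs C$. This cone is the image of the thin tree $\bigcup\{S(s)\mid g(s)=u\}$.

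Hence $Q(S,T(u))$, formed with the induced wiper, is admissible at all sufficiently late stages, and it was used at one of them. Thus $L\cong L(T(u))$, which is isomorphic to a closed interval of $K$. Lemma \ref{lm:local} now yields b), and Theorem \ref{thm:main} is proved.\hfill$\square$

\section{Features, remarks and open problems}

\subsection{Features of the model}

\begin{cor}\label{cor:free}
In the models of Theorems \ref{thm:main} and \ref{thm:big} there is exactly one small Souslin algebra up to isomorphism, and any two normal Souslin trees are isomorphic on a club of levels. No product of two normal Souslin trees is Souslin. In particular, it is consistent that there is a Souslin tree but no free Souslin tree.
\end{cor}
\begin{proof}
The first sentence follows from Lemma \ref{lm:standard}. So $T\otimes U$ is isomorphic on a club to $T\otimes T$, and the square of a Souslin tree always has an uncountable antichain.
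\end{proof}

\subsection{On the hypothesis $\dia$}

Since $\dia$ yields a free Souslin tree \cite{DJ}, it fails in our models. Thus it is not necessary for the existence of a chain homogeneous Souslin algebra. Nor is it sufficient. In \cite[\S8]{SF} this was shown, from a Mahlo cardinal, for algebras with additional homogeneity properties. We need neither assumption. The model below is the one in which Lamei Ramandi \cite{LR} showed that no Souslin tree embeds into all of its uncountable subsets.

\begin{thm}\label{thm:diamond}
Assume {\sf CH} and add $\aleph_2$ Cohen subsets of $\omega_1$ with countable conditions. In the extension $\dia$ holds and no Souslin algebra is chain homogeneous.
\end{thm}
\begin{proof}
It is well known that $\dia$ holds. Suppose that $\B$ is a chain homogeneous Souslin algebra. A maximal chain of a complete atomless subalgebra is closed under sums and products and has no jumps, so it is maximal in $\B$. By Lemma \ref{lm:standard} we may therefore assume that $\B=\RO T$, with $T$ normal and infinitely branching. By the $\aleph_2$-c.c.\ we may absorb $T$ into the ground model $V$. The remaining forcing is $\sigma$-closed, so $\B\in V$, and it adds a Cohen set $c\subseteq\omega_1$.

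Fix in $V$ a wiper on all levels of $T$. Define a second one by reversing the order of the immediate successors of each node with height in $c$. Let $K_0\in V$ and $K_1$ be the corresponding maximal chains. By Lemma \ref{lm:standard} some automorphism $\varphi$ of $\B$ carries $K_1$ onto $K_0$. Let $\dot\varphi$ be a name for it that is forced to be an automorphism.

Say that a condition $q$ \emph{splits} at $s\in T$ if there are $q_0,q_1\le q$ and incomparable $u_0,u_1\in T$ with $q_i\Vdash s\le_\B\dot\varphi(u_i)$. We claim that for densely many $q$ there is $s$ such that $q$ splits at no $s'\ge_Ts$. Otherwise there is $p$ such that every $q\le p$ splits on a dense open subset of $T$. Take a model $N\ni p,T,\dot\varphi$, fix $x\in T_\delta$ and let $T_\delta=\{y_n\mid n<\omega\}$. As $x$ is $N$-generic for $T$, we can choose a decreasing sequence of $p_n\le p$ in $N$ such that $p_n$ forces $x\le_\B\dot\varphi(u)$ for some $u$ incomparable with $y_n$. A lower bound forces that $x$ is disjoint from all $\dot\varphi(y_n)$. This is absurd, since $\sum y_n=1$.

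So there are such $q$ and $s$ with $q$ in the generic filter. Define in $V$
$$k(u)=\sum\{s'\ge_Ts\mid\text{some $q'\le q$ forces }s'\le_\B\dot\varphi(u)\}.$$
Then $s\cdot\varphi(u)\le k(u)\le s$. As $u$ runs through a level, the elements $k(u)$ are pairwise disjoint and the elements $s\cdot\varphi(u)$ sum to $s$. Hence $k(u)=s\cdot\varphi(u)$. Choose $t\in T$ with $\varphi(t)\le s$, so that $\varphi=k$ above $t$. For nodes $u,v$ on one level above $t$, $u$ precedes $v$ in the second wiper if and only if some member of $K_0$ contains $k(u)$ and is disjoint from $k(v)$. So a final segment of $c$ belongs to $V$, a contradiction.
\end{proof}

\subsection{Open problems}

The posets $\Sp(T)$ add reals, and the proof of Lemma \ref{lm:special} uses that their conditions are finite. We do not know whether reals must be added.

\begin{question}
Is the existence of exactly one Souslin line consistent with {\sf CH}? Is it consistent with $2^{\aleph_0}>\aleph_2$?
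\end{question}

There is also room left between Theorem \ref{thm:diamond} and the construction from $\dia^+$ in \cite{SF}.

\begin{question}
Does $\dia^*$ imply that there is a chain homogeneous Souslin algebra?
\end{question}

\end{document}
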